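\documentclass{article}
\usepackage{amsmath, amsthm, amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}

\newcommand\eps{\varepsilon}
\renewcommand\ge{\geqslant}
\renewcommand\le{\leqslant}
\newcommand\E{\mathbb{E}}
\newcommand\B{\mathcal{B}}
\newcommand\bX{\mathbf{X}}
\newcommand\bY{\mathbf{Y}}
\DeclareMathOperator{\cn}{cn}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\codim}{codim}

\title{The optimal constant in the Liebeck--Nikolov--Shalev conjecture for groups of Lie type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Gill, Lifshitz, Pyber, and Szab\'o, together with a companion paper of Lifshitz, proved that a finite simple group $G$ is a product of $O(\log|G|/\log|A|)$ conjugates of any subset $A$ with $|A|\ge2$. We determine the best constant for groups of Lie type. As $\log|G|/\log|A|$ tends to infinity, $(2+o(1))\log|G|/\log|A|$ conjugates suffice, and the constant $2$ cannot be lowered. We also show that alternating groups require a constant of at least $3$.

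Character theory reduces the problem to sets that lie in a small ball of the rank metric. We treat these sets by an entropy argument.
\end{abstract}

\section{Introduction}

Let $A$ be a subset of a nonabelian finite simple group $G$, and write $A^\sigma=\sigma^{-1}A\sigma$. By counting, a decomposition $G=A^{\sigma_1}\cdots A^{\sigma_k}$ needs $k\ge\log|G|/\log|A|$. Liebeck, Nikolov, and Shalev~\cite{LNS} conjectured that this bound is always attained up to a constant factor. Their conjecture is now a theorem, and this paper asks for the value of the constant.

\subsection{Products of conjugates}

For normal sets the conjecture is an earlier theorem of Liebeck and Shalev~\cite{LS01}. Gill, Pyber, Short, and Szab\'o~\cite{GPSS} proved it for groups of Lie type of bounded rank. Gill, Lifshitz, Pyber, and Szab\'o~\cite{GLPS} proved it for sets of size at least $|G|^c$. Lifshitz then settled the general case in the following form.

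\begin{thm}[\cite{Lif}]\label{thm:Lif}
For some absolute constant $c>0$, every subset $A$ of a finite simple group $G$ with $|A|\ge2$ has, for each $i$, conjugates satisfying $|A^{\sigma_1}\cdots A^{\sigma_i}|\ge\min(|A|^{ci},|G|)$.
\end{thm}

The constant $c$ is not specified in \cite{Lif}. It depends, among other things, on the small constant in the character bound of Larsen and Tiep~\cite{LT}.

\subsection{The optimal constant}

\begin{thm}\label{thm:main}
For every $\eps>0$ there exists $\delta>0$, such that the following holds. Let $G$ be a finite simple group of Lie type, and let $A\subseteq G$ satisfy $2\le|A|\le|G|^\delta$. Then for every positive integer $i$ there exist $\sigma_1,\ldots,\sigma_i\in G$ with
\[
|A^{\sigma_1}\cdots A^{\sigma_i}|\ge\min\bigl(|A|^{(1/2-\eps)i},\,|G|\bigr).
\]
\end{thm}

Larger sets need only boundedly many conjugates by \cite{GLPS}, so we obtain a bound for all subsets.

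\begin{corollary}\label{cor:main}
For every $\eps>0$ there exists $C>0$, such that every finite simple group $G$ of Lie type is a product of at most
\[
(2+\eps)\frac{\log|G|}{\log|A|}+C
\]
conjugates of any subset $A$ with $|A|\ge2$.
\end{corollary}

The constants $1/2$ and $2$ are best possible in each family of classical groups of unbounded rank (see Section~\ref{sec:end}). The restriction to Lie type is also necessary.

\begin{prop}\label{prop:alt}
Fix an integer $M\ge2$, let $n$ be sufficiently large, and let $H=A_{\lfloor n/M\rfloor}\le A_n$, so that $\log|A_n|/\log|H|\to M$. Then $A_n$ is not a product of fewer than $3M-9$ conjugates of $H$.
\end{prop}

We do not determine the optimal constant for alternating groups.

\subsection{Method}

We first use the generalized Frobenius formula of \cite{GLPS}, as Lifshitz does, but with a sharp character bound for elements of small support. This proves the theorem unless $A$ is concentrated in a small ball of the rank metric. For such sets the Fourier method gives only the constant $4$, since products of their conjugates have a large spike at the centre of a ball.

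For these sets we prove two statements. First, few conjugates of $A$ cover any ball of small radius, apart from one degenerate case that is treated directly. Second, the product of $(2+o(1))\log|G|/\log|A|$ suitable conjugates comes close to \emph{every} element of the group.

The second statement is the heart of the paper. If it fails, then a single element $g$ is far from the product for a fraction $|G|^{-O(1)}$ of all tuples of conjugators. Conditioning on this event costs only $O(\log|G|)$ in entropy. We take a random factorization of $g$ into arbitrary elements of small rank, and replace its factors one at a time by products of conjugates of elements of $A$. An upper bound on entropy shows that the next factor is always almost uniformly distributed. A coupling then replaces it at a negligible cost in distance.

Several ideas are borrowed. Deducing character bounds from random walks is due to Larsen and Tiep~\cite{LT}, and amplification by tensor powers to Guralnick, Larsen, and Tiep~\cite{GLT}. Fourier analysis on an abelian subgroup with a large normalizer is used in \cite{GLPS}. We pass to spread subfamilies as in \cite{ALWZ}, and we couple coordinate by coordinate as in Marton~\cite{Marton}.

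\section{Preliminaries}

\subsection{Conventions}

Write $L=L(A)=\log|G|/\log|A|$, and let $\cn(A)$ be the least number of conjugates of $A$ whose product is $G$. We write $B\prec A^j$ if $B\subseteq g_0Ag_1\cdots Ag_j$ for some group elements $g_i$. In that case $\cn(A)\le j\cn(B)$. Most of the paper is devoted to the following statement.

\begin{thm}\label{thm:seq}
Along every sequence of pairs $(G,A)$ with $G$ simple of Lie type, $|A|\ge 2$, and $L\to\infty$, we have $\cn(A)\le(2+o(1))L$.
\end{thm}

Asymptotic notation refers to such a sequence, and we pass to subsequences freely. The letter $c$, when used as a constant, is positive and may change from line to line. A sequence is \emph{bad} if $L\to\infty$ and $\liminf\cn(A)/L>2$.

Until Section~\ref{sec:end} we have $G=\Gamma/Z(\Gamma)$, where $\Gamma$ is $SL(V)$, $SU(V)$, $Sp(V)$ or $\Omega(V)$, with $V=F^n$ and $n\to\infty$. We regard odd-dimensional orthogonal groups in characteristic $2$ as symplectic groups. In the \emph{linear case} $\Gamma=SL(V)$ we set $\hat\Gamma=GL(V)$ and $\nu=2$. In the remaining \emph{form case}, $\hat\Gamma$ is the full isometry group and $\nu=1$. Logarithms and entropies are to base $q=|F|$. We set
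\[
h=\frac{\log|A|}{n},\qquad\text{so that}\qquad |G|=q^{\nu n^2/2+O(n)},\quad L\sim\frac{\nu n}{2h},\quad h=o(n).
\]
For $A\subseteq\Gamma$, the number $\cn(A)$ refers to its image in $G$.

\subsection{Character bounds and conjugacy classes}

The \emph{support} $\supp(g)$ is the codimension of the largest eigenspace, over $\overline F$, of a lift of $g$.

\begin{fact}\label{fact:known}
The following hold.
\begin{enumerate}
\item The number $k(G)$ of conjugacy classes is $q^{O(n)}$ \cite{FG}, and nontrivial characters of $\Gamma$ have degree at least $q^{cn}$ \cite{LaSe}.
\item For fixed $t>0$ we have $\sum_{\chi\ne1}\chi(1)^{-t}\to0$, where $\chi$ runs over irreducible characters \cite{LS05}.
\item We have $|g^G|\ge q^{cn\supp(g)}$, and $|\chi(g)|/\chi(1)\le\chi(1)^{-c\supp(g)/n}$ for irreducible $\chi$ \cite[Theorem A and Section 6]{LT}.
\item For every $\gamma>0$ there is $\delta>0$ such that $|C_G(g)|\le|G|^\delta$ implies $|\chi(g)|\le\chi(1)^\gamma$ for all irreducible $\chi$ \cite[Theorem 1.3]{GLT}.
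\item For $g\ne1$, every element of $G$ is a product of $O(\log|G|/\log|g^G|)$ conjugates of $g$ \cite{LS01}.
\item If $X\subseteq\Gamma$ and $|X|\ge|\Gamma|^c$, then $\Gamma\prec X^{O(1)}$.
\end{enumerate}
\end{fact}

In (6), the main theorem of \cite{GLPS} gives a bounded product that covers $\Gamma$ modulo its centre. The cube of that product is $\Gamma$, by Gowers' trick~\cite{NP}.

\subsection{The generalized Frobenius formula}

For an irreducible character $\chi$ and independent uniform $a,b\in A$, set
\[
\lambda(\chi)=\E\,\chi(a^{-1}b)/\chi(1)\ge0.
\]
Let $f$ be the density of $a_1\sigma_1a_2\cdots\sigma_{k-1}a_k$ with respect to the uniform measure, where the $a_i\in A$ are independent and uniform. Let $f^{=\chi}$ be its projection to the matrix coefficients of $\chi$. Iterating the formula of \cite{GLPS} (see also \cite[Sections 2 and 3]{Lif}) gives, for independent uniform $\sigma_i$,
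\begin{equation}\label{eq:frob}
\E\|f^{=\chi}\|_2^2=\chi(1)^2\lambda(\chi)^k,\qquad \E\|f^{=\chi}\|_\infty\le\chi(1)^2\lambda(\chi)^{k/2}.
\end{equation}
The second bound uses $\|f^{=\chi}\|_\infty\le\chi(1)\|f^{=\chi}\|_2$.

\subsection{The rank metric}\label{sec:rank}

Put $d(x,y)=\rk(x-y)$, and call $\|x\|=d(x,1)$ the \emph{rank} of $x$. Let $\B(t)=\{x\in\hat\Gamma:\|x\|\le t\}$. Write $[x]$ and $[x]'$ for the column space and the row space of $x-1$. Then
\begin{equation}\label{eq:rank}
d(x,y)\ge\|x\|+\|y\|-\dim([x]\cap[y])-\dim([x]'\cap[y]').
\end{equation}
In the form case $\ker(x-1)=[x]^\perp$, so the two intersections have the same dimension. Every element of $\hat\Gamma$ is within distance $O(1)$ of $\Gamma$. An element of $G$ of support $\rho<n/2$ has a unique representative of rank $\rho$ in $\hat\Gamma$ that is a scalar multiple of a lift.

Witt's lemma gives the following \emph{orbit estimate} (cf.\ \cite[Section 2]{LT}). Take a tuple of independent vectors and, in the linear case, of independent covectors, with $j\le n/4$ entries in total. Its $\Gamma$-orbit has size at least $q^{nj-O(j^2)}$.

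An element of rank $r$ can be written as
\[
a=1-X\omega^{-1}Y.
\]
Here the \emph{columns} of $X$ are any basis of $[a]$, the \emph{rows} of $Y$ are any basis of $[a]'$, and $\omega\in GL_r(F)$. In the form case we always take $Y=X^*$, the tuple of covectors obtained by pairing with the columns. Direct multiplication gives
\begin{equation}\label{eq:product}
a_1\cdots a_\ell=1-\bX\Omega^{-1}\bY,
\end{equation}
where $\bX$ and $\bY$ concatenate the $X_i$ and the $Y_i$. The matrix $\Omega$ is block upper triangular, with diagonal blocks $\omega_i$ and blocks $Y_iX_j$ for $i<j$. The $i$th block of $\bX\Omega^{-1}$ is $a_1\cdots a_{i-1}X_i\omega_i^{-1}$, and that of $\Omega^{-1}\bY$ is $\omega_i^{-1}Y_ia_{i+1}\cdots a_\ell$.

We regard $\omega$ as a form on $F^r$. For a subspace $J\le F^r$, let $X_J$ and $Y_J$ be the combinations of columns and rows specified by a basis of $J$. If $\omega|_J$ is nondegenerate, then a Schur complement computation gives
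\begin{equation}\label{eq:sub}
d(a,a_J)=r-\dim J,\qquad\text{where } a_J=1-X_J(\omega|_J)^{-1}Y_J.
\end{equation}

\subsubsection*{Wall forms}
In the form case, $1-X\omega^{-1}X^*$ is an isometry if and only if $\omega\pm\omega^*=X^*X$ and, for orthogonal groups, $v^T\omega v=Q(Xv)$ for all $v$. The sign is negative for symplectic groups. This is Wall's parametrization~\cite{Wall,MP}, and $\omega$ is the matrix of the \emph{Wall form} on $[a]$. In particular each $a_J$ is an isometry, and
\[
|\B(t)|\le q^{\beta(t)+O(n)},\qquad\text{where}\quad\beta(t)=\int_0^t(n-u)_+\,du.
\]
Thus $\beta(t)=nt-t^2/2$ for $t\le n$. There are $q^{2n+O(1)}$ elements of rank $2$.

A nondegenerate form in dimension at least $2$ is nondegenerate on some plane. Indeed, split off two anisotropic vectors in turn; if this is impossible, we reach an alternating form, which has a hyperbolic plane. The Gram determinant of a pair of vectors has degree at most $4$ over the prime field, so a proportion at least $c$ of all planes are nondegenerate. By \eqref{eq:product} and \eqref{eq:sub}, an element of even rank $t$ therefore has $q^{t^2/2+O(t)}$ factorizations into $t/2$ elements of rank $2$.

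\section{From character theory to growth}

\subsection{Products of random conjugates}

\begin{lem}\label{lem:walk}
Let $x_1,\ldots,x_m\in\hat\Gamma$ be independent random elements of rank $\rho$, with laws invariant under conjugation by $\Gamma$. Suppose that $1\le\rho=o(n)$ and $m\rho=O(n)$. Then for every $g\in\hat\Gamma$,
\[
\Pr[x_1\cdots x_m=g]\le q^{-\nu\beta(s)+o(n^2)},\qquad s=(\|g\|+m\rho)/2.
\]
\end{lem}
\begin{proof}
Let $g_i=g^{-1}x_1\cdots x_i$, and define $T_i$ by $\|g_i\|=\|g\|+i\rho-2T_i$. By \eqref{eq:rank} and the orbit estimate, the conditional probability of an increment $T_i-T_{i-1}=t$ is at most $q^{-\nu t(n-\|g_{i-1}\|)+O(\rho^2)}$.

If $g_m=1$, then $T_m=s$ and $\|g_i\|\le(m-i)\rho$. Adding the latter inequality to the definition of $T_i$ gives $\|g_i\|\le s-T_i$. Each of the $q^{O(n)}$ possible sequences $(T_i)$ thus has probability at most
\[
q^{-\nu\sum_i(T_i-T_{i-1})(n-s+T_{i-1})_++O(m\rho^2)}\le q^{-\nu\beta(s)+O(m\rho^2)}.\qedhere
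\]
\end{proof}

\begin{corollary}\label{cor:count}
In the form case, fix $m$ and let $t_1,\ldots,t_m\le n/2$. The number of tuples $(y_i)\in\prod\B(t_i)$ with $d(y_1\cdots y_m,g)=o(n)$ is at most
\[
q^{\sum\beta(t_i)-\beta\left((\|g\|+\sum t_i)/2\right)+o(n^2)}.
\]
\end{corollary}
\begin{proof}
The exponent is increasing in each $t_i$. At a cost of $q^{o(n^2)}$ we may therefore assume that $\|y_i\|=t_i$ is even and that the product equals $g$. Each tuple then gives $q^{\sum t_i^2/2-O(n)}$ factorizations of $g$ into elements of rank $2$. Now apply Lemma~\ref{lem:walk} to uniform elements of rank $2$.
\end{proof}

\begin{lem}\label{lem:char}
If $\supp(g)=\rho=o(n)$, then $|\chi(g)|/\chi(1)\le\chi(1)^{-(1-o(1))\rho/n}$, uniformly over the irreducible characters of $G$.
\end{lem}
\begin{proof}
Assume that $\rho\ge1$ and $\chi\neq1$, and let $m=\lceil n/\rho\rceil$. Apply Lemma~\ref{lem:walk} to $m$ random conjugates of the representative of $g$ and $m$ of its inverse. By Frobenius' formula in $\Gamma$,
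\[
\chi(1)^2|\chi(g)/\chi(1)|^{2m}\le|G|^{o(1)}.
\]
This proves the lemma when $\chi(1)\ge|G|^c$.

For smaller degrees, fix a small $\gamma>0$ and take $\delta$ from Fact~\ref{fact:known}(4). Choose $t$ so that $N=\chi(1)^t$ lies between $|G|^{\delta/5}$ and $|G|^{2\delta/5}$. At most a proportion $k(G)|G|^{-\delta}$ of the elements have a centralizer larger than $|G|^\delta$, so $\|\chi^t\|_2\le2N^\gamma$. By Cauchy--Schwarz, the constituents of $\chi^t$ of degree at most $N^{1-3\gamma}$ have total degree at most $2N^{1-2\gamma}k(G)^{1/2}\le N^{1-\gamma}$. The first case applies to the other constituents. Hence
\[
|\chi(g)/\chi(1)|^t\le N^{-\gamma}+N^{-(1-4\gamma)\rho/n}\le N^{-(1-5\gamma)\rho/n},
\]
where we used that $N^{1/n}\to\infty$.
\end{proof}

\subsection{Fourier anti-concentration}

We may arrange that $h\ge c$. Indeed, if $|B|^2|A|^2$ is smaller than every nontrivial conjugacy class, then a union bound gives $\sigma$ with $|BA^\sigma|=|B||A|$ (cf.\ \cite{GPSS}). Iterating, we replace a smaller set $A$ by some
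\begin{equation}\label{eq:group}
B\prec A^j\qquad\text{with}\qquad|B|=|A|^j=q^{\Theta(n)}.
\end{equation}
For the rest of this section assume $h\ge c$, so that $\chi(1)^{1/L}\ge1+c$ for $\chi\ne1$. Write $P(\rho)=\Pr[\supp(a^{-1}b)\le\rho]$ for independent uniform $a,b\in A$.

\begin{lem}\label{lem:anticode}
For $\rho=O(h)$ we have $P(\rho)\le|G|^{\rho/n}|A|^{-1+o(1)}$.
\end{lem}
\begin{proof}
Join distinct $a,b\in A$ if $\supp(a^{-1}b)\le\rho$, and let $d_0$ be the average degree. Pass to a subgraph of minimum degree at least $d_0/2$, and fix an integer $T$. Among the graph balls $B_0\subseteq\cdots\subseteq B_T$ around a vertex, some $j<T$ has $|B_{j+1}|\le|A|^{1/T}|B_j|$. Then $B_{j+1}$ spans at least $d_0|A|^{-1/T}|B_{j+1}|/4$ edges.

Translate the central vertex to $1$, and represent the elements of $B_{j+1}$ in $\B(T\rho)$. Suppose that $d(a,b)\le\rho$ and $\|b\|\le\|a\|$. By \eqref{eq:rank}, the codimensions of $[a]\cap[b]$ in $[b]$ and of $[a]'\cap[b]'$ in $[b]'$ add up to at most $\rho$. Given $a$, there are therefore at most $q^{\nu n\rho/2+O(T^2\rho^2)}$ choices for $b$. Since $\rho^2=o(nh)$ and $T$ is arbitrary, the lemma follows.
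\end{proof}

\begin{lem}\label{lem:lambda}
Fix $\theta>1/2$. If $P(\rho)\le|G|^{\theta\rho/n}|A|^{-1+o(1)}$ for all $\rho\le n/(\theta L)$, then
\[
\lambda(\chi)\le\chi(1)^{-(1-o(1))/(\theta L)}.
\]
In particular, this bound always holds for $\theta=1$.
\end{lem}
\begin{proof}
Let $\chi\ne1$ and $x=\chi(1)^{-1/(\theta L)}$, so that $|A|^{-1/(2\theta)}\le x\le1-c$. Fix $\gamma>0$, and write $\supp(a^{-1}b)=un/(\theta L)$. For $u\ge1-\gamma$ the character ratio is at most $x^{1-2\gamma}$, by Lemma~\ref{lem:char} for bounded $u$ and by Fact~\ref{fact:known}(3) for large $u$. Each of the $|A|^{o(1)}$ values $u<1-\gamma$ contributes at most
\[
|A|^{u-1+o(1)}x^u\le x\,|A|^{-\gamma(1-1/(2\theta))+o(1)}.
\]
Thus $\lambda(\chi)\le(1+o(1))x^{1-2\gamma}\le x^{1-3\gamma}$.
\end{proof}

\subsection{Covering or concentration in a ball}

\begin{prop}\label{prop:structure}
Consider a bad sequence with $h\ge c$, and pass to a suitable subsequence.
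\begin{enumerate}
\item For some $\rho=O(h)$ we have $|A|P(\rho)\ge q^{\nu n\rho/4}|A|^c$.
\item There is a bad sequence with $h\ge c$ and $A\subseteq\Gamma\cap\B(O(h))$.
\end{enumerate}
\end{prop}
\begin{proof}
If (1) fails, then Lemma~\ref{lem:lambda} applies for every $\theta>1/2$. For $k\sim(4\theta+\gamma)L$, with $\gamma>0$ fixed, \eqref{eq:frob} and Fact~\ref{fact:known}(2) give $\E\|f-1\|_\infty=o(1)$. Hence the sequence is not bad.

For (2), fix a small $\gamma$ and then a large $M$. Suppose first that $P(Mh)\le|A|^{-\gamma}$, and let $k\sim(2+\gamma)L$. By Fact~\ref{fact:known}(3), for $1<\chi(1)\le|G|^{\gamma/6}$ we have
\[
\lambda(\chi)\le|A|^{-\gamma}+\chi(1)^{-cM/L}\le\chi(1)^{-3/L}.
\]
By \eqref{eq:frob}, these characters contribute $o(1)$ to $f$ in expected $L_\infty$-norm. By Lemma~\ref{lem:lambda}, the characters of larger degree contribute at most $|G|^{-\gamma^2/7}$ in expected squared $L_2$-norm. So some $B\prec A^k$ has a complement of density at most $|G|^{-\gamma^2/8}$.

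Replacing $B$ by $B\{1,g\}$ for a suitable $g$ makes this density at most its square. Thus $O(\log(1/\gamma))$ such steps give all of $G$. The set $A^{-1}A$ contains an element of support greater than $Mh$, so Fact~\ref{fact:known}(3) and (5) give $\{1,g\}\prec A^{O(L/M+1)}$ for every $g$. This contradicts badness.

Hence some $a$ has $\supp(a^{-1}b)\le Mh$ for at least $|A|^{1-\gamma}$ elements $b\in A$. For at least a fraction $1/q$ of them, the chosen lifts of $a^{-1}b$ have the same dominant eigenvalue. A translate of this set of lifts lies in $\Gamma\cap\B(2Mh)$, and these translates form a bad sequence since $\gamma$ is small.
\end{proof}

\section{Sets contained in a small ball}

\subsection{Blocks of conjugates}

A \emph{pattern} is a subspace $J=J_1\oplus\cdots\oplus J_\ell$ of $(F^r)^\ell$, with $J_i\le F^r$. There are $q^{O(\ell r^2)}$ patterns.

\begin{lem}\label{lem:block}
Let $\ell\to\infty$ and $R=\ell r\le n/8$. Let $y=1-\bX\Omega^{-1}\bY$ be a product of independent uniform conjugates of $\ell$ given elements of rank $r$. With probability $1-o(1)$, the matrices $\bX$ and $\bY$ have rank $R$, and for every pattern $J$ the following holds. There is $z\in\hat\Gamma$, determined by $J$, $\bX_J$, $\bY_J$ and the $\omega_i$, with
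\[
d(y,z)\le R-\dim J+o(R).
\]
In the form case, $[z]$ is a subspace of $\bX J$ of codimension $o(R)$.
\end{lem}
\begin{proof}
The assertion about ranks follows from the orbit estimate for single vectors. The law of $\bX$ (of $(\bX,\bY)$ in the linear case) is at most $q^{O(\ell r^2)}=q^{o(R^2)}$ times the uniform law. On the full rank event, the same is then true of the array of blocks $Y_iX_j$ with $i<j$.

Suppose for the moment that this array is uniform. Fix $J$ and $\tau>0$, and split the indices of $\Omega|_J$ into intervals of length $b=\lceil\tau R\rceil\ge r$. The blocks in row interval $j$ and column interval $j+2$ are independent uniform $b\times b$ matrices. Reveal them in order, after all the other entries. By taking Schur complements, each one raises the rank of the submatrix built so far by at least the rank of a uniform $b\times b$ matrix. Hence $\Omega|_J$ has corank $O(\tau R)$, except with probability $O(\tau^{-1}q^{-\tau^2b^2})$. This survives the loss of $q^{o(R^2)}$ and a union bound over $J$. So with probability $1-o(1)$, every $\Omega|_J$ has corank $o(R)$. In the linear case the same argument applies to the block lower triangular matrix $\Omega-\bY\bX$.

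Let $J'$ be a common complement in $J$ to the left and right radicals of $\Omega|_J$. Then $\Omega|_{J'}$ is nondegenerate, and we take $z=y_{J'}$ as in \eqref{eq:sub}. In the linear case $z$ has the same corank as $(\Omega-\bY\bX)|_{J'}$, which is $o(R)$, and we replace it by a nearest invertible matrix.
\end{proof}

\begin{lem}\label{lem:centre}
Suppose that $h\ge c$ and $A\subseteq\Gamma\cap\B(r)$ with $r=O(h)$. Suppose that the column spaces of the elements of $A$ contain a common subspace of dimension $s$, and likewise for the row spaces. If $\ell\to\infty$ and $\ell r=o(n)$, then there is $B\prec A^\ell$ with
\[
|B|\ge|A|^{(1-o(1))\ell}\qquad\text{and}\qquad B\subseteq\Gamma\cap\B\bigl(\ell(r-s)+o(\ell r)\bigr).
\]
\end{lem}
\begin{proof}
Choose bases so that the first $s$ columns and rows are the same for all $a\in A$. At a cost of $q^{O(r^2)}$ we may assume that the rank and $\omega$ are also the same. Choose conjugators for which Lemma~\ref{lem:block} holds for half of the tuples in $A^\ell$, and take each $J_i$ to be spanned by the first $s$ coordinates. Then $z$ does not depend on the tuple, and we translate by an element of $\Gamma$ near $z^{-1}$. When $\bX$ and $\bY$ have full rank, the product determines them up to $q^{2\ell^2r^2}=|A|^{o(\ell)}$ choices.
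\end{proof}

\subsection{A minimal counterexample}

\begin{prop}\label{prop:regular}
If a bad sequence exists, then there are $\eps\in(0,1/10)$ and a sequence of sets $A\subseteq\Gamma$ with
\[
\cn(A)\ge(2+5\eps-o(1))L,\qquad h\to\infty,\qquad h=o(n).
\]
The elements of $A$ have a common rank $r=\Theta(h)$, and are written as $1-X\omega^{-1}Y$ with a common $\omega$, so that the following hold.
\begin{enumerate}
\item In the linear case, either some columns or some rows (possibly none) are designated as \emph{frozen}, and these are the same for all $a\in A$. In the form case nothing is frozen.
\item Let $T=\lfloor\sqrt{n/r}\rfloor$, and let $Z$ be spanned by the columns of at most $T$ elements of $A$. For uniform $a\in A$, the expectation of $\dim([a]\cap Z)$ exceeds the number of frozen columns by at most $o(r)$. The same holds for rows.
\item Each matrix $X$ occurs for at most $|A|^{1-1/\nu+o(1)}$ elements.
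\end{enumerate}
\end{prop}
\begin{proof}
Proposition~\ref{prop:structure}(2), followed by Lemma~\ref{lem:centre} with $s=0$, gives a sequence that satisfies the displayed conditions for some $\eps$ and has $A\subseteq\B(r)$ with $r=O(h)$. For this $\eps$, choose such a sequence with the least possible $\lim r/h$. The infimum is attained, by diagonalization. Passing to a subset, we may assume that all elements have rank exactly $r$.

Let $\kappa=(r/n)^{1/4}$. Choose $W\le V$ and $K\le V^*$ with $\dim W+\dim K$ maximal, subject to the condition that $W\le[a]$ and $K\le[a]'$ for a fraction at least $q^{-\kappa n(\dim W+\dim K)}$ of $A$. In the form case use only $W$. Pass to these elements; this loses a factor $|A|^{o(1)}$.

By Lemma~\ref{lem:centre} and minimality, one of $W,K$ has dimension $o(r)$, and in the form case $W$ does. Choose the columns and rows to begin with fixed bases of $W$ and $K$. In the linear case, freeze the basis of the larger of the two spaces. Fix $\omega$ at a cost of $q^{r^2}$.

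Now (3) is automatic in the form case. In the linear case, call $X$ heavy if it occurs more than $|A|^{1/2}$ times. If at most half of the elements have a heavy $X$, discard them. Otherwise keep only these elements and transpose. Since there are at most $|A|^{1/2}$ heavy matrices, (3) holds in both cases.

Finally, let $Z$ be as in (2), so that $\dim Z\le\kappa^2n$. By maximality,
\[
\Pr[\dim([a]\cap Z)\ge\dim W+j]\le q^{j\kappa^2n-j\kappa n+O(r^2)}.
\]
This is $o(1)$ for $j=\lceil\kappa r\rceil$, since $\kappa^2nr=r^2/\kappa^2$. The argument for rows is the same.
\end{proof}

\section{Covering small balls}

\subsection{Sums of conjugates in an abelian group}

Let $V'$ be the natural module, or its dual, for a classical group $\Gamma'$ of dimension $n-o(n)$. Let $t=o(n)$ and $P\subseteq\Hom(F^t,V')$. Call $P$ \emph{$\kappa$-spread} if the restriction of a uniform element of $P$ to any subspace of dimension $u$ takes each value with probability at most $q^{-\kappa nu}$.

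Every $P$ has a subset of size at least $|P|q^{-\kappa nt}$, a translate of which is $\kappa$-spread in some $\Hom(F^t/U_0,V')$. To see this, take $U_0$ of maximal dimension such that some fibre of restriction to $U_0$ has size at least $|P|q^{-\kappa n\dim U_0}$.

Characters of $\Hom(F^t,V')$ correspond to maps $\xi\colon V'\to F^t$, and there are at most $q^{(n+t)u}$ of rank $u$. Let $\mu$ be the uniform measure on $P$, and let $\xi$ have rank $u$. Suppose that the restriction to the image of $\xi$ takes each value with probability at most $q^{-nb}$. Parseval's identity on that image, together with the orbit estimate, gives
\begin{equation}\label{eq:parseval}
\E_{\sigma\in\Gamma'}|\hat\mu(\xi\sigma)|^2\le q^{-nb+O(u^2)}.
\end{equation}

\begin{lem}\label{lem:sum}
If $|P|\ge q^{c_0nt}$ for a constant $c_0>0$, then a sum of $O(1)$ sets $\sigma P$ with $\sigma\in\Gamma'$ contains a coset of $\Hom(F^t/U_0,V')$, where $\codim U_0\ge c_0t/2$.
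\end{lem}
\begin{proof}
Pass to a $\kappa$-spread subset with $\kappa=c_0/2$, and convolve $\lceil8/\kappa\rceil$ independent random images of it. By \eqref{eq:parseval}, the expected sum of the absolute values of the nontrivial Fourier coefficients is at most $\sum_{u\ge1}q^{2nu-(4-o(1))nu}<1$.
\end{proof}

In the linear case, for a surjection $K\colon V\to F^t$, put
\[
N_K=\{1+UK:KU=0\}\cong\Hom(F^t,\ker K).
\]
Matrices $1+UK\in\Gamma$ with the same value of $KU$ lie in a single coset of $N_K$.

\subsection{Sets with a common row space}

\begin{lem}\label{lem:row}
In the linear case, suppose that $h\to\infty$ and that all elements of $A\subseteq\Gamma$ have the same row space, of dimension $r=O(h)$. Then $\cn(A)\le(2+o(1))L$.
\end{lem}
\begin{proof}
Fix $\gamma\in(0,1/2)$, let $\ell\to\infty$ slowly, and put $t=\lfloor\ell h/(1+\gamma)\rfloor$ and $\kappa=\ell^{-1/4}$. Choose $K\colon V\to F^t$ whose rows span a space containing the common row space. Pass to a coset of $N_K$, at a cost of $q^{tr}$, and then to a spread subset. We obtain a $\kappa$-spread set $P\subseteq\Hom(F^s,\ker K)$ of size $q^{nh'}$, where $h'\sim h$ and $h'\le s\le r$. For every surjection $\phi\colon F^t\to F^s$ we have $\{1+U\phi K:U\in P\}\prec A$. On a subspace of dimension $u$, each value has probability at most $q^{-nb(u)}$, where
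\[
b(u)=\max(\kappa u,\ h'-s+u).
\]

\emph{Step 1: covering most of $N_K$.} Choose linear maps $\phi_1,\ldots,\phi_\ell\colon F^t\to F^s$ at random. For a subspace $Z\le F^t$ of dimension $j\ge1$, write $u_i=\dim\phi_iZ$. A given value of $u_i$ has probability $O(q^{-(s-u_i)(j-u_i)})$. By a union bound, we may choose surjections with
\[
\sum_i(s-u_i)(j-u_i)\le j(t-j)+O(\ell\log s)\qquad\text{for all }Z.
\]
Dividing by $js$ gives $\sum u_i\ge\gamma\ell\min(j,s)/4$. Hence $\sum b(u_i)\ge2j$ when $j\le s\sqrt\ell$. For larger $j$, dividing by $j-s$ gives $\sum(s-u_i)\le t-j+o(t)$, and so
\[
\sum b(u_i)\ge\ell h'-t+j-o(t)\ge(1+\gamma/2)j.
\]
Convolve the uniform measures on the sets $\sigma_iP\phi_i$, for random $\sigma_i\in SL(\ker K)$. By \eqref{eq:parseval}, the expected sum of the squared nontrivial Fourier coefficients is at most
\[
\sum_{j\ge1}q^{(n+t)j-(1+\gamma/2-o(1))nj}\le q^{-\gamma n/3}.
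\]
So there is $E\prec A^\ell$ that contains all but a fraction $q^{-\gamma n/3}$ of $N_K$. In particular $N_K\prec A^{2\ell}$.

\emph{Step 2: covering most of $\Gamma$.} Write $V=V_0\oplus V_1\oplus\cdots\oplus V_m$, where $\dim V_i=t$ for $i\ge1$ and $t_0=\dim V_0\sim\sqrt{nt}$. Let $N_i$ be the group $N_K$ for the projection onto $V_i$. For $i\ge1$, let $E_i\subseteq N_i$ be a conjugate of $E$. The group $N_0$ lies in a product of $\lceil t_0/t\rceil$ conjugates of $N_1$. Applying Fact~\ref{fact:known}(6) to $SL(V_0)$, we see that the pointwise stabilizer $S=N_0SL(V_0)$ of $V_+=V_1\oplus\cdots\oplus V_m$ satisfies $S\prec A^{o(L)}$.

Consider the tuples $(x_0,\ldots,x_m)\in N_0\times E_1\times\cdots\times E_m$ for which each block $U_{0i}$, $i\ge1$, is injective. Here $U_{ji}\colon V_i\to V_j$ denote the blocks of $x_i-1$. There are $(1-o(1))q^{mtt_0+mt(n-t)}$ such tuples.

We bound the number of them with a given restriction of $g=x_0\cdots x_m$ to $V_+$. This restriction and $x_0$ determine the tuple. Put $y=x_0^{-1}g$. For $v\in V_i$ we have
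\[
y\Bigl(v-\sum_{1\le j<i}U_{ji}v\Bigr)=v+U_{0i}v+\sum_{j>i}U_{ji}v.
\]
The leading block of $y$ on $V_1\oplus\cdots\oplus V_{i-1}$ is invertible. So $g|_{V_+}$ and $U_{10},\ldots,U_{i-1,0}$ determine $U_{ji}$ for $0\le j<i$. The $V_i$-component of the displayed equation then determines $U_{i0}U_{0i}$, which leaves $q^{t(t_0-t)}$ choices for $U_{i0}$.

Thus there are at least $(1-o(1))q^{mtn}$ distinct restrictions. Hence $N_0E_1\cdots E_mS$ contains more than half of $\Gamma$, and its square is $\Gamma$. We have used $2m\ell+o(L)\le(2+2\gamma+o(1))L$ conjugates.
\end{proof}

\subsection{Balls}

\begin{prop}\label{prop:balls}
Along a subsequence of the sequence of Proposition~\ref{prop:regular}, there is a constant $C$ such that for every fixed $\eta>0$,
\[
\Gamma\cap\B(\eta n)\prec A^k\qquad\text{for some }k\le(C\eta+o(1))L.
\]
\end{prop}
\begin{proof}
It suffices to find $j=o(L)$ with $\Gamma\cap\B(cjr)\prec A^{O(j)}$. Indeed, an element of rank $t$ is joined to $1$ by $O(t)$ steps of length at most $2$, and we may move the points of this path into $\Gamma$. By Proposition~\ref{prop:structure}(1), some $a\in A$ is within distance $\rho$ of at least $q^{\nu n\rho/4}|A|^c$ elements $b\in A$.

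\emph{The linear case.} By \eqref{eq:rank}, and after transposing if necessary, for half of these elements $[a]'\cap[b]'$ has codimension at most $\rho/2$ in $[b]'$. Hence $|A|^c$ of them have the same row space, and $|A|^c$ lie in a coset of some $N_K$ with $K$ of rank $r$. Apply Lemma~\ref{lem:sum}. Every $N_{K'}$ with $K'$ of rank at most $r$ lies in a bounded product of conjugates of the resulting subgroup. So $N_{K'}\prec A^{O(1)}$ for all such $K'$.

By Lemma~\ref{lem:row}, the elements of $A$ have at least $|A|^c$ distinct row spaces. Take one element for each. Choose $K\colon V\to F^r$ that is injective on $[x]$ for a quarter of these elements $x$, and rewrite them as $x=1-XY$ with $KX=1$. Fix $W\colon F^r\to V$ with $KW=1$. Then $u=1-(X-W)K$ lies in $N_K$, and
\[
uxu^{-1}=1-WYu^{-1},\qquad\text{where }Yu^{-1}=Y\text{ on }\ker K.
\]
Thus $N_KAN_K$ contains $|A|^c$ elements with the same column space. By the previous paragraph, the transposes of the groups $N_{K'}$ are also $\prec A^{O(1)}$.

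Write $V=S\oplus S'$ with $\dim S=r$. We have shown that $N^+=1+\Hom(S',S)$ and $N^-=1+\Hom(S,S')$ are $\prec A^{O(1)}$. So is $SL(S)$, by Fact~\ref{fact:known}(6). Let $x\in\Gamma\cap\B(r)$. Conjugating by $N^+$ makes the projection of $[x]$ to $S$ injective, and conjugating by $N^-$ then moves $[x]$ into $S$. The resulting element lies in $SL(S)N^+$. This proves the claim with $j=1$.

\emph{The form case.} By \eqref{eq:rank} and pigeonholing, we may assume that all the spaces $[b]$ contain a common subspace of dimension at least $r-\rho/2$. Lemma~\ref{lem:centre} gives $B\prec A^j$, with $j\to\infty$ slowly, that we may take to have a common rank $r'=\Theta(jr)$ and a common $\omega$, and that satisfies
\[
|B|\ge q^{(1/2+c)nr'}.
\]
By the orbit estimate, we may choose four conjugates of $B$ so that a fraction $q^{-O(r'^2)}$ of the quadruples have independent and pairwise orthogonal column spaces. For their products $y$ we have $\Omega=\omega\otimes1_4$.

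The standard dot product on the prime field has a totally isotropic plane $M$ in dimension $4$. Then $\Omega$ vanishes on $J=F^{r'}\otimes M$, which has half the total dimension. It follows that $K=\bX J$ is totally singular. Moreover, if $v\in K^\perp$, then $\Omega^{-1}\bX^*v\in J^\perp=J$, so $(y-1)K^\perp\subseteq K$. There are at most $q^{2nr'+O(r'^2)}$ choices for $K$ and $y|_K$. Hence $q^{cnr'}$ of the products lie in one coset of $N_K$, which here denotes the group acting trivially on $K$ and on $K^\perp/K$.

Write $V=K\oplus V'\oplus K^*$, where $K^*$ is a totally singular space paired with $K$ and $V'=(K+K^*)^\perp$. Restriction to $V'$ gives a homomorphism from $N_K$ onto $\Hom(V',K)$, with kernel of size $q^{O(r'^2)}$. By Lemma~\ref{lem:sum}, there is $E\prec B^{O(1)}$ inside $N_K$ that maps onto $\Hom(V',K_1)$, where $K_1\le K$ and $\dim K_1\ge cr'$.

Let $S=K\oplus V_0\oplus K^*$, with $V_0\le V'$ nondegenerate of dimension $2r'$, and let $\Gamma(S)$ be the pointwise stabilizer of $S^\perp$ in $\Gamma$. Then $|E\cap\Gamma(S)|\ge q^{cr'^2}$, so $\Gamma(S)\prec B^{O(1)}$ by Fact~\ref{fact:known}(6). Put $t=\lfloor\dim K_1/10\rfloor$. For each totally singular $K_2\le S$ of dimension $t$ we have
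\[
N_{K_2}\subseteq\Gamma(S)E\Gamma(S).
\]
To see this, move $K_2$ into $K_1$ by $\Gamma(S)$, and match the action on $S^\perp$ by an element of $E$.

Now let $x\in\Gamma\cap\B(t)$. Choose paired totally singular spaces $K_2,K_2^*\le S\cap[x]^\perp$ of dimension $t$. Some element of $N_{K_2^*}$ acts on $[x]$ as $v\mapsto v+\phi(v)$, with $\phi\colon[x]\to K_2^*$ injective. Some element of $N_{K_2}$ then maps the image into $K_2\oplus K_2^*\le S$. Hence $x\in N_{K_2^*}N_{K_2}\Gamma(S)N_{K_2}N_{K_2^*}$, and so $\Gamma\cap\B(t)\prec B^{O(1)}$.
\end{proof}

\section{Covering up to a small distance}

\begin{prop}\label{prop:net}
For the sequence of Proposition~\ref{prop:regular} and every fixed $\eta>0$, some product of at most $(2+3\eps)L$ conjugates of $A$ comes within distance $\eta n$ of every element of $\Gamma$.
\end{prop}

\subsection{Set-up}

We use $m$ \emph{blocks} of $\ell$ factors each, where $\ell\sim(2+2\eps)L/m$ is even. The constant $m$ is chosen so that $R=\ell r\le\eps n/20$. A block has $p_1$ unfrozen columns and $p_2$ unfrozen rows. In the form case rows are not counted, and $p_2=0$. Put $p=p_1+p_2$. By Proposition~\ref{prop:regular}(3) and counting, we may choose an integer $e\sim\ell h/\nu\sim(1+\eps)n/m$ with
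\begin{equation}\label{eq:e}
e\le p_1,\qquad\nu e\le p,\qquad(m-2)e\ge(1+0.8\eps)n.
\end{equation}
By the same property, once all but $i$ independent combinations of the unfrozen columns are prescribed, the number of tuples in $A^\ell$ is at most
\begin{equation}\label{eq:spread}
|A|^\ell q^{-n(e-i)_++o(n^2)}.
\end{equation}

For each of the $m\ell$ factors, we fix in advance the images of the frozen vectors or covectors under its conjugator. The choice is arbitrary for columns, and is made in Section~\ref{sec:linear} for rows. Let $\Sigma$ be the set of tuples of conjugators with these images; it is a product of cosets. In the form case, keep only those tuples for which, in each block, the conclusion of Lemma~\ref{lem:block} holds for all but $o(1)$ of $A^\ell$. This retains at least half of $\Sigma$.

Suppose that the proposition fails. Then some $g\in\Gamma$ is at distance more than $\eta n$ from the product for at least $|\Sigma|/(2|\Gamma|)$ of the retained tuples. Fix $g$, and let $\sigma=(\sigma_1,\ldots,\sigma_m)$ be uniform among these tuples, where $\sigma_u$ lists the conjugators of block $u$. Thus
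\begin{equation}\label{eq:sigma}
H(\sigma)\ge\log|\Sigma|-O(n^2).
\end{equation}

\subsubsection*{Real blocks and model blocks}
A \emph{real block} is the list of columns and rows of the conjugates, by $\sigma_u$, of a tuple $a\in A^\ell$. Its \emph{value} is the product of these conjugates.

In the form case, a \emph{model block} is an element of $\B(R)$, and is its own value. In the linear case, it is a pair $(X,Y)$ of $n\times R$ and $R\times n$ matrices that has the frozen entries of the block, and whose value $1-XY$ is invertible. The distance between two such pairs is $\rk(X-X')+\rk(Y-Y')$.

Each real block $x$ gives a model block $\Pi(x)$ with the same value. In the linear case we take $\Pi(x)=(\bX\Omega^{-1},\bY)$ if no column is frozen, and $\Pi(x)=(\bX,\Omega^{-1}\bY)$ otherwise. This map is injective, by the formulas following \eqref{eq:product}. In the form case the fibres of $\Pi$ are controlled by the next lemma.

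\begin{lem}\label{lem:fibre}
In the form case, let $J$ be a pattern of codimension $i$. At most $q^{i^2/2+o(n^2)}$ real blocks with $\bX$ injective have a given value and a given $\bX_J$.
\end{lem}
\begin{proof}
Let $E_1,\ldots,E_\ell$ be the column spaces of the factors. By \eqref{eq:product}, the Wall form of the value is triangular with respect to them. So $E_1,\ldots,E_{j-1}$ determine $E_j+\cdots+E_\ell$, on which the form is nondegenerate. Inside this space, $E_j$ is orthogonal on one side to the known spaces $X_{j'}J_{j'}$ with $j'>j$. Thus $E_j$ lies in a known space of dimension $r+\sum_{j'>j}\codim J_{j'}$. Choosing the $\codim J_j$ missing columns in turn gives at most $q^{i^2/2+ri}$ possibilities.
\end{proof}

\subsubsection*{Deficiency}
We write $\approx$, $\lesssim$, $\gtrsim$ for relations up to $o(n^2)$. Each unfrozen column or row has \emph{nominal entropy} $n$, and a model block in the form case has nominal entropy $\beta(R)$. The \emph{deficiency} $D(\xi)$ is the nominal entropy of $\xi$ minus $H(\xi)$. In $D(\xi\mid\zeta)$ we count only the part of $\xi$ that is not contained in $\zeta$. Deficiencies satisfy the chain rule and are $\gtrsim0$.

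From now on, patterns refer to the unfrozen columns or rows. A \emph{random pattern} may depend on all the other variables and on additional randomness. Its entropy is $O(m\ell r^2)=o(n^2)$, so conditioning on it is harmless.

We say that an estimate with error $o(n)$ holds \emph{overwhelmingly} if, for each fixed $\tau>0$, the error exceeds $\tau n$ with probability at most $q^{-c(\tau)n^2}$. Suppose that an estimate about the data specified by a pattern holds overwhelmingly under the uniform law, for every fixed pattern. Then it holds with probability $1-o(1)$ for the data specified by a random pattern, provided that these data have deficiency $o(n^2)$. Indeed, an exceptional event of probability $\alpha$ forces deficiency at least $\alpha c(\tau)n^2-o(n^2)$.

\subsection{Two entropy lemmas}

\begin{lem}\label{lem:couple}
Two random model blocks of deficiency $o(n^2)$ can be coupled so that their expected distance is $o(n)$.
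\end{lem}
\begin{proof}
We first couple a random $N\times N'$ matrix of deficiency $o(n^2)$, where $N,N'\le n$, with a uniform matrix. Fix $\tau>0$; we may assume $N>\tau n$. Given the earlier columns, a column has deficiency $o(n)$ on average. So, outside an event of average probability $o(1)$, its conditional probabilities are at most $q^{-N+\tau n/2}$. By the leftover hash lemma~\cite{HILL}, there is a linear surjection $\pi\colon F^N\to F^{N-\lceil\tau n\rceil}$ under which the conditional law of a column is, on average, within $o(1)$ of uniform in total variation. Couple the columns one at a time with uniform columns, making their images under $\pi$ agree as often as possible. The difference has expected rank at most $\tau n+o(n)$. This proves the lemma in the linear case.

In the form case, the bound on $|\B(t)|$ shows that $\E\|y\|=R-o(n)$. Multiplying by elements of rank one, we may assume that $\|y\|=R$. Choose a uniform basis $X$ of $[y]$. Fix a sesquilinear form $B$ on $V$ that satisfies the conditions of Section~\ref{sec:rank}. Then
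\[
\omega=B(X,X)+M\mp M^*+\omega_0,
\]
where $\rk\omega_0\le1$; this last term is needed only for symplectic groups in characteristic $2$. Choose $M$ uniformly among the $q^{R^2/2+O(n)}$ solutions. The pair $(X,M)$ determines $y$ up to $q^{O(n)}$ choices. Its entropy is therefore $\gtrsim\beta(R)+R^2+R^2/2=nR+R^2$, and the first paragraph applies to $X$ and $M$. Finally, $d(y,y')=O(\rk(X-X')+\rk(M-M')+1)$.
\end{proof}

The next lemma is the reason that the loss in \eqref{eq:sigma} is affordable.

\begin{lem}\label{lem:overlap}
Consider some of the blocks. Let $\sigma'$ be their conjugators, let $a$ be a random tuple of elements of $A$, and let $x$ be the resulting real blocks. Let $w$ be a random variable such that $H(\sigma'\mid w)$ is within $O(n^2)$ of its maximal possible value. Then there is a random pattern $J$ of columns and rows with
\[
H(x\mid J,x_J,w)+H(a\mid J,a_J)\gtrsim H(x\mid\sigma',w)+n\,\E\codim J.
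\]
Here $a_J$ and $x_J$ denote the combinations of columns and rows specified by $J$. If $a$ is uniform and independent of $(\sigma',w)$, then $D(x\mid w)\approx0$.
\end{lem}
\begin{proof}
Take $T=\lfloor\sqrt{n/r}\rfloor$ copies $(a^j,x^j)$ that are conditionally independent given $(\sigma',w)$. In each factor, let $J^j$ consist of the combinations of unfrozen columns of the $j$th copy that lie in the span of the frozen columns and the columns of earlier copies. Define its row part in the same way. These spaces are the same for $a$ and for $x$, since the copies share their conjugators.

There are $O(n/r)$ factors. Hence, given the earlier copies, $(J^j,a^j_{J^j},x^j_{J^j})$ takes at most $q^{O(nTr)}$ values. The $j$th copy therefore has conditional entropy at most
\[
H(a^j\mid J^j,a^j_{J^j})+H(x^j\mid J^j,x^j_{J^j},w)+O(nTr).
\]
Given all the copies, the conjugators are prescribed on $\sum_j\codim J^j$ further independent vectors and covectors. By the orbit estimate, their conditional entropy falls short of its maximal value by at least $n\sum_j\E\codim J^j-O(nT^2r)$.

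On the other hand, the joint entropy of $\sigma'$ and all the copies, given $w$, equals $H(\sigma'\mid w)+TH(x\mid\sigma',w)$. Compare the two computations and divide by $T$. The error is $O(n^2/T+nTr)=o(n^2)$, so the required inequality holds for some $J=J^j$.

In the last case $H(x\mid\sigma',w)=H(a)$, and $\E\dim J=o(n)$ by Proposition~\ref{prop:regular}(2). So the inequality gives $H(x\mid w)\gtrsim n\,\E\codim J$, which is the nominal entropy up to $o(n^2)$.
\end{proof}

\subsection{Replacing model blocks by real blocks}

Let $\Delta=\beta((\|g\|+mR)/2)$ in the form case, and $\Delta=n^2$ in the linear case. Put $\delta=np-\ell\log|A|$. A \emph{configuration at stage $t$} is a random tuple
\[
C=(x_1,\ldots,x_t,y_{t+1},\ldots,y_m)
\]
of $t$ real blocks followed by model blocks, jointly distributed with $\sigma_{\le t}$. A column pattern $J$ on the real blocks is \emph{admissible} if it has codimension $e$ in each block. Let $\Xi_J$ consist of $J$, the combinations of columns that it specifies, and, in the linear case, the rows of all $m$ blocks. We shall construct configurations with the following properties.
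\begin{enumerate}
\item[(a)] $\sigma_{\le t}$ has its prescribed law. For each $u\le t$, the block $x_u$ comes from a uniform tuple in $A^\ell$ that is independent of $\sigma_u$.
\item[(b)] The product of the values is at expected distance $o(n)$ from $g$.
\item[(c)] $D(C\mid\sigma_{\le t})\lesssim\Delta+t\delta$.
\item[(d)] $D(\Xi_J)\approx0$ for every random admissible pattern $J$.
\end{enumerate}

The geometry of the group enters through the following lemma, which is proved in the next two subsections.

\begin{lem}\label{lem:model}
There is a configuration at stage $0$ satisfying \textup{(a)--(d)}. Moreover, suppose that a configuration at stage $t<m$ satisfies \textup{(a)}, \textup{(b)}, \textup{(d)} and $D(C)\lesssim\Delta$. Then for every random admissible $J$,
\[
D(C\mid\Xi_J,y_{t+1})\gtrsim\Delta.
\]
\end{lem}

\begin{proof}[Proof of Proposition~\ref{prop:net}]
At stage $m$, properties (a) and (b) contradict the choice of $g$. It therefore suffices to pass from stage $t$ to stage $t+1$. Write $x=(x_1,\ldots,x_t)$, $y=y_{t+1}$ and $\sigma'=\sigma_{\le t}$.

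\emph{Step 1.} Let $w$ be trivial or equal to $y$, and suppose that $D(\Xi_J\mid w)\approx0$ for every random admissible $J$. We claim that the mutual information satisfies
\begin{equation}\label{eq:info}
I(x;\sigma'\mid w)\gtrsim t\delta.
\end{equation}
Since $H(w)=O(n^2)$, Lemma~\ref{lem:overlap} applies by \eqref{eq:sigma}. It gives a pattern $J$ with
\[
I(x;\sigma'\mid w)\gtrsim H(x_J\mid J,w)+n\,\E\codim J-H(a\mid J,a_J).
\]
Let $i_u$ be the codimension of the column part of $J$ in block $u$, and put $\Lambda=\sum_u(e-i_u)_+$. By \eqref{eq:spread},
\[
H(a\mid J,a_J)\lesssim t\ell\log|A|-n\,\E\Lambda.
\]
Choose an admissible $J'$ that, in each block, contains or is contained in the column part of $J$. The part of $x_J$ that belongs to $\Xi_{J'}$ omits $\Lambda$ dimensions, and has deficiency $o(n^2)$ given $w$. So
\[
H(x_J\mid J,w)\gtrsim n\,\E(\dim J-\Lambda).
\]
Combining the three estimates gives \eqref{eq:info}.

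\emph{Step 2: the next block is almost uniform.} By (c), (d) and Step 1 with $w$ trivial,
\[
D(C)=D(C\mid\sigma')-I(C;\sigma')\lesssim\Delta.
\]
Lemma~\ref{lem:model} and the chain rule now give
\begin{equation}\label{eq:joint}
D(\Xi_J,y)\approx0\quad\text{for every random admissible }J,\qquad D(C\mid y)\gtrsim\Delta.
\end{equation}
So Step 1 also applies with $w=y$. Therefore
\[
D(C\mid\sigma')=D(y\mid\sigma')+D(C\mid y)+I(C;\sigma'\mid y)\gtrsim D(y\mid\sigma')+\Delta+t\delta.
\]
Comparing with (c), we obtain $D(y\mid\sigma')\approx0$.

\emph{Step 3: coupling.} Sample $\sigma_{t+1}$ from its conditional law given $\sigma'$. Let $x_{t+1}$ come from an independent uniform tuple in $A^\ell$, and put $y'=\Pi(x_{t+1})$. By \eqref{eq:sigma} and Lemma~\ref{lem:overlap}, $D(x_{t+1}\mid\sigma')\approx0$. Hence $D(y'\mid\sigma')\approx0$, using Lemma~\ref{lem:fibre} with $J=0$ in the form case.

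Conditionally on $\sigma'$, couple $y$ and $y'$ by Lemma~\ref{lem:couple}. Extend the coupling so that, given $\sigma'$, the variables
\[
C,\qquad y,\qquad y',\qquad(x_{t+1},\sigma_{t+1})
\]
form a Markov chain. Replace $y$ by $x_{t+1}$, and call the new configuration $C^+$. Properties (a) and (b) persist. Let $C^-$ denote the $m-1$ unchanged blocks. By the Markov property,
\[
D(C^+\mid\sigma_{\le t+1})=\delta+D(C^-\mid x_{t+1},\sigma_{\le t+1})\le\delta+D(C^-\mid y,\sigma')\lesssim\delta+D(C\mid\sigma').
\]
This gives (c).

For (d), take a random admissible pattern on the first $t+1$ blocks, and let $\Xi$ be the data that it specifies in $C^-$. By \eqref{eq:joint}, $D(\Xi,y)\approx0$. Since $y$ and $y'$ are at expected distance $o(n)$, we have $H(y\mid y')\approx0$, and so $D(\Xi,y')\approx0$. By the Markov property,
\[
H(x_{t+1}\mid\Xi,y')\gtrsim H(x_{t+1}\mid C,y',\sigma')=H(x_{t+1}\mid y',\sigma').
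\]
The right hand side is $\gtrsim np$ minus the nominal entropy of $y'$. Thus $D(\Xi,x_{t+1})\approx0$, which implies (d).
\end{proof}

\subsection{Proof of Lemma~\ref{lem:model} in the form case}

\subsubsection*{The initial configuration}
Let $N=mR\ge n$ and $s=\min(n,(\|g\|+N)/2)$. We build a sequence of $N/2$ elements. The first $\lfloor(N-s)/2\rfloor$ are independent uniform elements of rank $2$. Call the inverse of the product so far, multiplied on the right by $g$, the remainder. As long as the remainder has rank at most $n-\sqrt n$, each step raises its rank by $2$, except with probability $q^{-\sqrt n+O(1)}$. So it ends with rank between $s-o(n)$ and $s$, with probability $1-o(1)$.

Next, split off elements of rank $2$ from the remainder, by choosing uniform nondegenerate planes for its Wall form, until its rank is at most $1$. Fill any unused positions with the identity. The entropy of the sequence is
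\[
\gtrsim n(N-s)+s^2/2=nN-\Delta.
\]
Multiply consecutive groups of $R/2$ elements to obtain $y_1,\ldots,y_m$. With probability $1-o(1)$, the column spaces within each group are independent. For the group that meets both phases, this holds because its planes are chosen in spaces of dimension at least $n/3$. So each $y_u$ arises from at most $q^{R^2/2+O(n)}$ sequences. Hence $D(C)\lesssim\Delta$. Property (b) is clear, and (a) and (d) are vacuous.

\subsubsection*{The lower bound}
By (a) and Lemma~\ref{lem:block}, with probability $1-o(1)$ the value of each $x_u$ is $z_uy_u'$, where $z_u$ is determined by $\Xi_J$ and $\|y_u'\|\le e+o(n)$. By Lemma~\ref{lem:fibre}, $y_u'$ and $\Xi_J$ determine $x_u$ up to $q^{e^2/2+o(n^2)}$ choices. Put
\[
y=y_{t+1},\qquad w=(z_1\cdots z_t)^{-1}g,\qquad j=t(R-e),\qquad k=te+(m-t-1)R.
\]
Move the $z_u$ and $y$ to the left of the product, conjugating the $y_u'$ accordingly. Since $\beta(e)+e^2/2=ne$, Corollary~\ref{cor:count} and (b) give
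\begin{equation}\label{eq:formbound}
D(C\mid\Xi_J,y)\gtrsim\E\,\beta\bigl((\|y^{-1}w\|+k)/2\bigr).
\end{equation}
By \eqref{eq:e}, $k\ge(1+0.8\eps)n$.

The span of $R-e$ uniform vectors meets a given space of dimension at most $n-R$ in dimension $o(n)$, overwhelmingly. By (d) and \eqref{eq:rank}, each $z_u^{-1}$ therefore raises the rank by $R-e-o(n)$, unless the rank already exceeds $n-R$. Hence, with probability $1-o(1)$,
\[
\min(\|g\|+j,\ n-2R)-o(n)\le\|w\|\le\|g\|+j.
\]
Let $b=n-\|g\|-j$. If $b\le\eps n/2$, then $\|y^{-1}w\|+k\ge2n$ with probability $1-o(1)$, and the right hand side of \eqref{eq:formbound} is $\gtrsim n^2/2\ge\Delta$.

Suppose that $b>\eps n/2\ge10R$, so that $\|w\|=n-b-o(n)$. Define $\tau\in[0,R]$ by $\|y^{-1}w\|=\|w\|+R-2\tau$. The argument of $\beta$ in \eqref{eq:formbound} is then $s_0-\tau-o(n)$, where $s_0=(\|g\|+mR)/2$. Since
\[
n-s_0+R=(b+n+R-k)/2\le b/2,
\]
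we get
\[
D(C\mid\Xi_J,y)\gtrsim\Delta-0.5\,b\,\E\tau.
\]
On the other hand, \eqref{eq:rank} gives $\tau\le(R-\|y\|)/2+\dim([w]\cap[y])$. Counting column spaces and Wall forms, we see that at most $q^{\beta(R)-\tau(b-R)+O(n)}$ elements of $\B(R)$ have a given value of $\tau$. Therefore $D(y\mid\Xi_J)\gtrsim0.9\,b\,\E\tau$. The chain rule now gives
\[
\Delta\gtrsim D(C)\gtrsim\Delta+0.4\,b\,\E\tau.
\]
So $b\,\E\tau\approx0$, which completes the proof.\qed

\subsection{Proof of Lemma~\ref{lem:model} in the linear case}\label{sec:linear}

\subsubsection*{Surviving vectors}
Given $\Xi_J$, each of the $\ell$ factors of a real block, and each model block as a whole, has the form $z-UY'$. Here $z$ and $Y'$ are known, $U$ consists of the unknown columns, and $Y'$ consists of independent combinations of the rows. Each block has at least $e$ unknown columns.

Apply a product of such factors to a vector. We say that the vector \emph{survives} if its current position is annihilated by each $Y'$ that it meets. Each factor then acts on it as $z$. So the space of survivors and their trajectories are determined by $\Xi_J$, and distinct survivors have distinct positions.

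Suppose that all rows, including the frozen ones, and all known unfrozen columns are uniform. Each row of $Y'$ then lowers the dimension $d$ of the space of surviving positions, except with probability $q^{-d}$. So after $v$ blocks,
\begin{equation}\label{eq:alive}
\text{the surviving positions have dimension at most }(n-ve)_++o(n),
\end{equation}
overwhelmingly. This remains true if fixed invertible matrices are inserted between the blocks.

If there are frozen rows, choose them at random. By Markov's inequality and a union bound over patterns, we may fix them so that the following hold when the remaining data are uniform.
\begin{itemize}
\item Estimate \eqref{eq:alive} holds overwhelmingly for all runs of consecutive real blocks and all admissible patterns.
\item With probability $1-o(1)$, the rows of all the blocks span $V^*$.
\item The frozen rows of any set of blocks have rank within $o(n)$ of the maximum possible.
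\end{itemize}
This choice is made before $g$.

Suppose that no column is frozen. Take two disjoint sets of blocks, with $v$ blocks in total, and let $Z_1,Z_2$ be the common kernels of their rows. Then, overwhelmingly,
\begin{equation}\label{eq:old}
\dim(Z_1\cap gZ_2)\le(n-ve)_++o(n).
\end{equation}
Indeed, one of the two sets has at least $v(R-p_2)/2$ frozen rows, and together they have $vp_2$ uniform rows. These numbers add up to $vp/2\ge ve$.

\subsubsection*{The initial configuration}
Suppose first that no column is frozen. Choose the unfrozen rows uniformly, conditioned on all the rows spanning $V^*$. Choose $(W_u)$ uniformly among the solutions of $\sum_uW_uY_u=1-g$. These data have deficiency $\approx n^2$.

Put $P_u=1-\sum_{i\le u}W_iY_i$. Given the rows, $P_u$ is uniform among the matrices that agree with $1$ on $Z_1=\bigcap_{i\le u}\ker Y_i$ and with $g$ on $Z_2=\bigcap_{i>u}\ker Y_i$. Its expected corank is at most $\dim(Z_1\cap gZ_2)+O(1)$, which is $o(n)$ on average by \eqref{eq:old}.

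If $P_{u-1}$ is invertible, then $Y_u$ is injective on $\ker P_u$. So we can make $P_u$ invertible by changing $W_u$ by a matrix of rank $\dim\ker P_u$. Do this for $u=1,\ldots,m$ in turn, and set $X_u=P_{u-1}^{-1}W_u$. Then $1-X_uY_u=P_{u-1}^{-1}P_u$, and the product of these values is within expected distance $o(n)$ of $g$. The changes cost $o(n^2)$ in entropy, so (a)--(d) hold.

If some columns are frozen, write the values as $z_u-U_uY_u'$. Choose the rows that multiply the frozen columns uniformly, subject to each $z_u$ being invertible; this event has probability at least $c$. Moving the $z_u$ to the right reduces the problem to the previous case, with no frozen rows and with $p_1\ge e$ rows in each block.

\subsubsection*{The lower bound}
Identifying blocks with their values, put
\[
P=y_{t+2}\cdots y_m\,g^{-1}\,x_1\cdots x_t.
\]
By (b), $P$ is at expected distance $o(n)$ from $y_{t+1}^{-1}$, so $H(P\mid y_{t+1})\approx0$. Let $Z$ be the space of vectors that survive this product.

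Given $P$ and $\Xi_J$, reveal the unknown matrices $U$ from left to right. Consider a factor $z-UY'$, and a vector that survives all the factors to its right. Its position on reaching the factor is known. So is its position on leaving it, from $P$ and the factors to the left. Hence $U$ is determined on the image under $Y'$ of the surviving positions. The dimensions of these images add up to $n-\dim Z$. Therefore
\[
D(C\mid\Xi_J,y_{t+1})\gtrsim n(n-\E\dim Z).
\]
By (d), it remains to show that $\dim Z=o(n)$ overwhelmingly under the uniform law of $\Xi_J$. If no row is frozen, this follows from \eqref{eq:alive} and \eqref{eq:e}.

Suppose that some rows are frozen, so that no column is. A vector passes through $x_t,x_{t-1},\ldots$ in this order. Let $S_v$ be the space of surviving positions after $v$ real blocks. Let $O_v$ be the space of vectors that are annihilated by all rows of the remaining real blocks, and whose images under $g^{-1}$ are annihilated by all rows of $y_{t+2},\ldots,y_m$. By \eqref{eq:alive} and \eqref{eq:old},
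\[
\dim S_v\le(n-ve)_++o(n),\qquad\dim O_v\le(n-(m-1-v)e)_++o(n).
\]
Let $Z_v\le Z$ consist of the survivors whose position after $v$ blocks lies in $O_v$. Then $Z_0\le\cdots\le Z_t=Z$ and $\dim Z_0=o(n)$. We show that $\dim(Z_v/Z_{v-1})=o(n)$.

If $(v-1)e\ge n$ or $(m-1-v)e\ge n$, then already $\dim Z_v=o(n)$. Otherwise \eqref{eq:e} gives
\[
\dim(S_{v-1}+O_v)\le2n-(m-2)e+o(n)\le n-R.
\]
The $v$th block changes the position of a survivor by $\bX\alpha$, where $\alpha$ lies in the pattern of that block and depends linearly on the survivor. Moreover, $\alpha=0$ exactly when all rows of the block annihilate the position. So $Z_v/Z_{v-1}$ embeds in the space of those $\alpha$ in the pattern for which $\bX\alpha\in S_{v-1}+O_v$. The matrix $\bX_J$ of this block is uniform, and is independent of $S_{v-1}$ and $O_v$. Hence this space has dimension $o(n)$, overwhelmingly.\qed

\section{Completing the proofs}\label{sec:end}

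\begin{proof}[Proof of Theorem~\ref{thm:seq}]
Suppose first that the rank is bounded. Gluck's bound~\cite{Gluck} gives $|\chi(g)|/\chi(1)\le|G|^{-c}$ for $\chi\ne1$ and $g\ne1$. So
\begin{equation}\label{eq:gluck}
\lambda(\chi)\le|A|^{-1}+|G|^{-c}\le|A|^{-1+o(1)}\qquad(\chi\ne1).
\end{equation}
By \eqref{eq:frob}, $\E\|f-1\|_\infty\le|G||A|^{-(1/2-o(1))k}$, which proves the theorem in this case.

If the rank tends to infinity and the theorem fails, take the sequence of Proposition~\ref{prop:regular}. Take $C$ from Proposition~\ref{prop:balls}, and fix $\eta$ with $C\eta<\eps$. By Proposition~\ref{prop:net}, we have $\Gamma=B\cdot(\Gamma\cap\B(\eta n))$, where $B$ is a product of at most $(2+3\eps)L$ conjugates of $A$. Hence $\cn(A)\le(2+4\eps)L$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Consider a sequence of counterexamples $(G,A,i)$ with $L\to\infty$. Let $k=\cn(A)\le(2+o(1))L$; we may assume that $i<k$.

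If $i=o(k)$, split a decomposition of $G$ into $\lceil k/i\rceil$ groups of at most $i$ consecutive factors. One of the groups has a product of size at least $|G|^{1/\lceil k/i\rceil}\ge|A|^{(1/2-o(1))i}$.

Otherwise $i=\Theta(L)$. In unbounded rank, apply \eqref{eq:frob} and Lemma~\ref{lem:lambda}, after the grouping \eqref{eq:group} if necessary. We obtain a density $f$, supported on a set $B\prec A^i$, with
\[
\|f\|_2^2\le\sum_\chi\chi(1)^{2-(1-o(1))i/L}\le|G|^{1-i/(2L)+o(1)}.
\]
In bounded rank the same final bound follows from \eqref{eq:gluck}. By Cauchy--Schwarz, $|B|\ge|G|/\|f\|_2^2\ge|A|^{(1/2-o(1))i}$. In both cases we have a contradiction.
\end{proof}

Corollary~\ref{cor:main} follows from Theorem~\ref{thm:seq} when $L$ is large, and from \cite{GLPS} when $L$ is bounded.

\subsubsection*{Optimality}
In a classical group, let $A$ be the image of $\Gamma\cap\B(2)$. Then $|A|=q^{2\nu n+O(1)}$, so $L\sim n/4$. A product of $i$ conjugates of $A$ consists of elements of support at most $2i$. By counting, $G$ contains elements of support $n-o(n)$. Hence $\cn(A)\ge(2-o(1))L$.

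\section{Alternating groups}

The obstruction here comes from viewing a product of conjugates as a switching network (cf.\ Pippenger and Yao~\cite{PY}).

\begin{proof}[Proof of Proposition~\ref{prop:alt}]
Put $m=\lfloor n/M\rfloor$. Suppose that $A_n$ is a product of $k\le3M$ conjugates of $H$. Let $I_1,\ldots,I_k$ be their supports, in the order in which they act. These sets cover $[n]$. Let $f(x)$ and $l(x)$ be the first and last index of a set containing $x$.

Given a factorization of a permutation $g$, follow each point through the factors. Say that it \emph{visits} $I_j$ if its position at step $j$ lies in $I_j$. There are $km$ visits in total. The point $x$ first visits $I_{f(x)}$, and last visits $I_{l(gx)}$.

List $[n]$ in order of $f$, and again in order of $l$. Let $g$ send the first list to a uniformly random cyclic shift of the second. Call a pair $(a,b)$ \emph{used} if it equals $(f(x),l(gx))$ for some $x$. Each pair is used with probability at most $2m/n$.

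A point with only one visit has $f(x)=l(gx)$, and the expected number of such points is at most $m$. A point with exactly two visits, to $I_a$ and $I_b$, passes through a position $z$ for which $I_a$ and $I_b$ are consecutive among the sets containing $z$. There are at most $km$ such triples $(z,a,b)$, and each carries one point. The expected number of triples with $(a,b)$ used is at most $2km^2/n\le6m$.

Hence, for some shift, every factorization of $g$ makes at least $3n-8m$ visits. If $g$ is odd, we interchange two of its values, which lowers this bound by at most $4$. Thus $km\ge3n-8m-4$, and so $k\ge3M-9$.
\end{proof}

\end{document}
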